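# The generalized Wehrl conjecture for all compact Lie groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every irreducible representation of every compact connected Lie group, we prove that coherent states maximize every convex integral functional of the Husimi function. If the convex function is not affine and the maximum is finite, they are the only maximizers, and the inequality is stable with the optimal exponent. A Faber–Krahn inequality on all flag manifolds follows. The proof uses operator convolution to replace the rank-one window by a projection of higher rank. The second variation of the resulting functional is then controlled by Berndtsson's complex Prékopa theorem.

## 1. Introduction

Let $G$ be a compact connected Lie group with Haar probability measure $dg$. Let $V$ be an irreducible unitary representation with $\dim V>1$, highest weight $\lambda$ and unit highest weight vector $v$. Write $R_+$ for the positive roots and $\delta$ for their half-sum. Inner products are linear in the first variable, and $xy^*$ is the operator $z\mapsto\langle z,y\rangle x$.

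A *state* is an operator $\rho\ge0$ of trace one. It is *coherent* if $\rho=(gv)(gv)^*$ for some $g\in G$, and a unit vector $f$ is coherent if $ff^*$ is. The *Husimi function* of an operator $\rho$ is
$$Q_\rho(g)=\langle\rho\,gv,gv\rangle .$$
We abbreviate $Q_{ff^*}$ to $Q_f$. For a state, $Q_\rho$ is real analytic, takes values in $[0,1]$ and has mean $1/\dim V$. Hence $0<Q_\rho<1$ almost everywhere. The quantity
$$\Delta(\rho)=1-\max_GQ_\rho$$
vanishes exactly at the coherent states.

**Theorem 1.** Let $\Phi:(0,1)\to\mathbb R$ be convex.

(a) For every state $\rho$,
$$\int_G\Phi(Q_\rho)\,dg\le\int_G\Phi(Q_v)\,dg=\int_{(0,1)^{R_+}}\Phi\Big(\prod_{\beta\in R_+}r_\beta^{(\lambda,\beta)/(\delta,\beta)}\Big)\,dr .\tag{1}$$

(b) If $\Phi$ is not affine and the right side of (1) is finite, there is $c=c(G,\lambda,\Phi)>0$ such that, for every state $\rho$,
$$\int_G\Phi(Q_v)\,dg-\int_G\Phi(Q_\rho)\,dg\ge c\,\Delta(\rho).\tag{2}$$
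In particular, equality holds in (1) only for coherent states.

The power of $\Delta$ in (2) is optimal: take $\Phi$ Lipschitz and $\rho=(1-\varepsilon)vv^*+\varepsilon I/\dim V$.

**Corollary 2 (Faber–Krahn inequality).** Let $\Omega\subset G$ have measure strictly between $0$ and $1$. Let $\Omega^*=\{Q_v>t\}$ be the superlevel set of the same measure. Then every state satisfies
$$\int_\Omega Q_\rho\,dg\le\int_{\Omega^*}Q_v\,dg .$$
Equality holds if and only if, for some $g\in G$, we have $\rho=(gv)(gv)^*$ and $\Omega=g\Omega^*$ up to a null set.

**Corollary 3.** For every state $\rho$ and $0<p<1$,
$$\int_GQ_\rho^p\,dg\ge\prod_{\beta\in R_+}\frac{(\delta,\beta)}{(p\lambda+\delta,\beta)},\qquad \int_G\log Q_\rho\,dg\ge-\sum_{\beta\in R_+}\frac{(\lambda,\beta)}{(\delta,\beta)} .$$
In each inequality, equality holds exactly for coherent states.

### Previous results

Lieb [L] proved Wehrl's entropy conjecture for the Heisenberg group and conjectured its analogue for $SU(2)$. The entropy corresponds to $\Phi(s)=s\log s$. Results for compact groups are of two kinds.

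*All convex functions, special representations.* Lieb and Solovej proved (1) for $SU(2)$ [LS1] and for the symmetric representations of $SU(N)$ [LS2], and proposed extending it to other groups and representations. For $SU(2)$, the equality cases are due to Frank [F] and to Kulikov, Nicola, Ortega-Cerdà and Tilli [KNOT]. Stability is due to García-Ferrero and Ortega-Cerdà [GO]. For symmetric representations of $SU(N)$, both are due to Nicola, Riccardi and Tilli [NRT1, NRT2]. The case of general representations is listed as open in [St].

*All representations, special functions.* Sugita [Su] treated $\Phi(s)=s^p$ for integers $p\ge2$. In 2026 Zhang treated the entropy and all real $p>1$, with uniqueness, for every compact connected semisimple group. We quote Zhang's theorem from [R, §1].

Theorem 1 removes both restrictions. For arbitrary $(G,V)$, what is new is the inequality for all convex $\Phi$, uniqueness and stability in that generality, and Corollaries 2 and 3. Bounds on moments do not imply these statements, because $(s-t)_+$ is not a positive mixture of powers modulo affine functions. The theorem covers, for example, Slater determinants in $\Lambda^k\mathbb C^N$ and fermionic Gaussian states in the half-spin representations.

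Lieb and Solovej obtained their results from a majorization theorem for certain quantum channels. Reuvers [R] found that this stronger statement fails for general representations, already for $U(3)$. So a different argument is needed.

### The method

Our first step can be phrased in the language of Berge, Berge, Luef and Skrettingland [BBLS], who carried Werner's operator convolutions [W] over to the affine group. A squared wavelet transform is a convolution of two operators, so its window may be an operator of any rank. Moreover, averaging the transform amounts to convolving the window. On a compact group, for operators $\rho,S$ and a measure $\nu$, put
$$(\rho\star S)(g)=\operatorname{tr}(\rho\,gSg^{-1}),\qquad \nu\star S=\int_G kSk^{-1}\,d\nu(k).$$
Then $Q_\rho=\rho\star vv^*$, and
$$\big(\rho\star(\nu\star S)\big)(g)=\int_G(\rho\star S)(gk)\,d\nu(k).\tag{3}$$

We take $\nu$ to be Haar measure on one suitably chosen root subgroup $SU(2)$. The window becomes a multiple of a projection $\Pi$ of rank $n+1$. The $SU(2)$ theorem then replaces the hinge function $(s-t)_+$ by a smoother function $\Psi$, with no loss at coherent states (§3). The weight $s^2\Psi''(s)$ is a truncated power $s^{-1/n}$, and the root is chosen so that Berndtsson's theorem applies to this exponent (§4). Applying that theorem in high tensor powers gives the sign of a trace of the second variation (§5). This identifies the maximizers (§6). Stability is proved in §7.

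Testing a second variation in directions supplied by the symmetry group is an idea of Hersch, used for sharp inequalities by Frank and Lieb [FL]. We claim no novelty for that step. Reducing stability to a Hessian at the coherent state follows [NRT2].

## 2. Notation and two quoted theorems

The centre of $G$ acts by scalars, and surjective homomorphisms preserve Haar probability measure. We may therefore assume that $G$ is semisimple and simply connected.

The space $i\mathfrak g$ acts by Hermitian operators, and the Killing form $(\cdot,\cdot)$ is positive definite on it. Let $T$ be the maximal torus, and regard weights as elements of $i\mathfrak t$. Choose root vectors with $e_{-\beta}=e_\beta^*$ and $[e_\beta,e_{-\beta}]=\beta$. Let $(X_j)$ be an orthonormal basis of $i\mathfrak g$.

The Casimir operator $C=\sum_jX_j^2$ acts on the irreducible module $V_\nu$ of highest weight $\nu$ by the scalar $|\nu|^2+2(\nu,\delta)$. If $\mu\in i\mathfrak t$ is dominant, its largest eigenvalue on $V_\nu$ is $(\mu,\nu)$. Every weight $\nu\ne\lambda$ of $V$ satisfies $|\nu|\le|\lambda|$, and hence
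$$(\lambda,\nu)<|\lambda|^2 .\tag{4}$$

**Choice of the root.** Let $\alpha$ be a simple root for which $n=2(\lambda,\alpha)/(\alpha,\alpha)$ is largest. Then $n\ge1$. We have $(\lambda,\beta)\le n(\delta,\beta)$ for simple $\beta$, and hence for all $\beta\in R_+$. Put
$$R'=R_+\setminus\{\alpha\},\qquad\kappa=\sum_{\beta\in R'}\beta=\delta+s_\alpha\delta .$$
The reflection $s_\alpha$ permutes $R'$, so $(\kappa,\beta)>(\delta,\beta)$ for $\beta\in R'$. Thus
$$(\kappa,\beta)>0\quad\text{and}\quad(\lambda,\beta)\le n(\kappa,\beta)\qquad(\beta\in R').\tag{5}$$

Let $K\cong SU(2)$ be the root subgroup of $\alpha$, and let $L=TK$. Put $\mathfrak u^\pm=\operatorname{span}\{e_{\pm\beta}:\beta\in R'\}$. Let $P\subset G_{\mathbb C}$ be the parabolic subgroup with Lie algebra $\mathfrak l_{\mathbb C}+\mathfrak u^+$, and let $M=G/L=G_{\mathbb C}/P$. Define
$$W=\operatorname{span}\{v,e_{-\alpha}v,\dots,e_{-\alpha}^nv\}.$$
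This is the irreducible $K$-module of dimension $n+1$. It is also the sum of the weight spaces of $V$ with weights in $\lambda+\mathbb Z\alpha$.

Let $\zeta\in i\mathfrak t$ satisfy $(\zeta,\alpha)=0$ and $(\zeta,\gamma)=1$ for the other simple roots $\gamma$. Then $W$ is the top eigenspace of $\zeta$, with eigenvalue $(\zeta,\lambda)$. Consequently $PW=W$ and $\mathfrak u^+W=0$. Also $Z^kW\perp W$ for $Z\in\mathfrak u^-$ and $k\ge1$. The last three facts also hold for $W^{\otimes m}\subset V^{\otimes m}$.

Apart from standard Lie theory, we use two published results.

**Theorem A** ([LS1]; with equality cases, [F, Theorem 4]). If $\Phi:[0,1]\to\mathbb R$ is convex and $y\in W$ is a unit vector, then
$$\int_K\Phi(|\langle y,kv\rangle|^2)\,dk\le\int_0^1\Phi(r^n)\,dr .$$
Equality holds if $y\in\mathbb C\cdot Kv$. If $\Phi$ is not affine, it holds only then.

**Theorem B** ([B, Theorem 1.1]). Let $M$ be a connected projective manifold with a smooth positive volume form $dx$. In holomorphic coordinates write $dx$ as $e^{-\psi}$ times Lebesgue measure, and suppose the local functions $\psi$ are plurisubharmonic. Let $\varphi$ be continuous on $\mathbb C\times M$, with $\psi(x)+\varphi(\tau,x)$ locally plurisubharmonic in $(\tau,x)$. Then
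$$\tau\longmapsto-\log\int_Me^{-\varphi(\tau,x)}\,dx$$
is subharmonic.

For $0<t<1$ define
$$H_t(\rho)=\int_G(Q_\rho-t)_+\,dg,$$
and write $H_t(f)=H_t(ff^*)$. Sections 3–6 prove the following.

**Proposition 4.** Every state satisfies $H_t(\rho)\le H_t(v)$, with equality only if $\rho$ is coherent.

## 3. Enlarging the window

Let $\Pi$ be the orthogonal projection onto $W$. By Schur's lemma, $\Pi=(n+1)\,dk\star vv^*$, where $dk$ is Haar measure on $K$. Put $\Pi_g=g\Pi g^{-1}$ and
$$U_f(g)=(ff^*\star\Pi)(g)=\|\Pi_gf\|^2 .$$
By (3), $U_f(g)$ is $n+1$ times the average of $Q_f$ over $gK$. The projection $\Pi_g$ depends only on the point $x=gL\in M$, so we also write $\Pi_x$. If $x=gP$ with $g\in G_{\mathbb C}$, the range of $\Pi_x$ is $gW$.

Fix $t\in(0,1)$ and define
$$\Psi(s)=\int_0^1(sr^n-t)_+\,dr\quad(s\ge0),\qquad E(f)=\int_G\Psi(U_f)\,dg .$$
The function $\Psi$ vanishes on $[0,t]$. For $s\ge t$ we have $\Psi'(s)=\big(1-(t/s)^{1+1/n}\big)/(n+1)$. Thus $\Psi'$ is Lipschitz, and
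$$s^2\Psi''(s)=\frac tn\Big(\frac ts\Big)^{1/n}\mathbf 1_{\{s>t\}}\qquad(s\ne t).\tag{6}$$

**Lemma 5.** For every unit vector $f$ we have $H_t(f)\le E(f)$, with equality if $f$ is coherent. If $f\in W$ and equality holds, then $f$ is coherent.

*Proof.* For $k\in K$ we have $Q_f(gk)=|\langle\Pi g^{-1}f,kv\rangle|^2$, and $\|\Pi g^{-1}f\|^2=U_f(g)$. Theorem A, applied to $s\mapsto(U_f(g)s-t)_+$, gives
$$\int_K(Q_f(gk)-t)_+\,dk\le\Psi(U_f(g)).\tag{7}$$
Integration over $G$ proves the inequality.

The cone $\Gamma=\mathbb C\cdot Kv$ is closed, and it is $K_{\mathbb C}$-stable by the Iwasawa decomposition. Consider the elements $g=\exp(Z)\exp(ze_{-\alpha})b$, where $Z\in\mathfrak u^-$, $z\in\mathbb C$ and $b$ lies in the Borel subgroup. They form the big Bruhat cell, which is dense in $G_{\mathbb C}$. For such $g$, the vector $\Pi gv$ is a multiple of $\exp(ze_{-\alpha})v$. Hence $\Pi gv\in\Gamma$ for all $g$. So for coherent $f$, (7) is an equality everywhere.

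Finally, suppose $f\in W$ and $H_t(f)=E(f)$. Both sides of (7) are continuous, so they agree at the identity, where $U_f=1$. Theorem A gives $f\in\Gamma$. ∎

## 4. A log-concavity lemma

**Lemma 6.** Let $m\ge1$, and let $\tau\mapsto\xi_\tau\in V^{\otimes m}$ be antiholomorphic on $\mathbb C$. Put
$$u_\tau(x)=\|\Pi_x^{\otimes m}\xi_\tau\|^{2/m},\qquad J(\tau)=\int_M\min\big\{1,(t/u_\tau)^{1/n}\big\}\,dx,$$
where $dx$ is the $G$-invariant probability measure. Then $-\log J$ is subharmonic.

*Proof.* Near a point $gP$ with $g\in G$, use the holomorphic chart
$$Z=\sum_{\beta\in R'}z_\beta e_{-\beta}\longmapsto g\exp(Z)P .$$

*Step 1: the curvature of $dx$.* The cotangent space of $M$ at the base point is the $P$-module $\mathfrak u^+$. So the canonical bundle is the homogeneous line bundle with fibres $\mathbb C\,gw$, where $w$ is a unit vector proportional to $\bigwedge_{\beta\in R'}e_\beta$ in the exterior algebra of $\mathfrak g_{\mathbb C}$. This is a highest weight vector of weight $\kappa$.

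The invariant volume form corresponds to the invariant metric on this bundle. Hence, in the chart, $\psi=\log\|\exp(Z)w\|^2$ up to a pluriharmonic function. Its Levi form at $Z=0$ is
$$\|Zw\|^2=\sum_{\beta\in R'}(\kappa,\beta)|z_\beta|^2 .$$
By (5), $\psi$ is plurisubharmonic.

*Step 2: a curvature comparison.* We claim that
$$\|Z\theta\|^2\le mn\,\|Zw\|^2\qquad(Z\in\mathfrak u^-,\ \theta\in W^{\otimes m},\ \|\theta\|=1).\tag{8}$$
Let $Y\in i\mathfrak l$ be the $\mathfrak l_{\mathbb C}$-component of $[Z^*,Z]$. We have $Z^*\theta=0$, and elements of $\mathfrak u^\pm$ have expectation zero in $\theta$. Therefore $\|Z\theta\|^2=\langle Y\theta,\theta\rangle$.

For $l\in L$, replacing $(Z,\theta)$ by $(\operatorname{Ad}(l)Z,l\theta)$ changes neither side of (8), and it replaces $Y$ by $\operatorname{Ad}(l)Y$. So we may assume that $Y\in i\mathfrak t$ and $(\alpha,Y)\ge0$. Then $Y$ is the Cartan component of $[Z^*,Z]$, namely $\sum|z_\beta|^2\beta$. The weights of $W^{\otimes m}$ have the form $m\lambda-k\alpha$ with $k\ge0$. Hence
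$$\|Z\theta\|^2\le m(\lambda,Y)=m\sum_{\beta\in R'}(\lambda,\beta)|z_\beta|^2,$$
and (8) follows from (5).

*Step 3: plurisubharmonicity.* Suppose $u_{\tau_0}(gP)>0$, so that $\log u$ is smooth near this point. Let $\theta$ be the normalization of $\Pi^{\otimes m}g^{-1}\xi_{\tau_0}$. At $x=g\exp(Z)P$, the vector $g\exp(Z)\theta$ lies in the range of $\Pi_x^{\otimes m}$. Consequently
$$m\log u_\tau(x)\ge\log|\langle g\exp(Z)\theta,\xi_\tau\rangle|^2-\log\|\exp(Z)\theta\|^2,$$
with equality at $(\tau,Z)=(\tau_0,0)$. At that point the Levi form of the left side therefore dominates that of the right side.

The first term on the right is pluriharmonic near $(\tau_0,0)$. Also $\log\|\exp(Z)\theta\|^2=\|Z\theta\|^2+O(|Z|^3)$. So the Levi form of $\psi+\frac1n\log u$ in the variables $(\tau,Z)$ is at least
$$\|Zw\|^2-\frac{\|Z\theta\|^2}{mn}\ge0 .$$
Thus $\psi+\frac1n\log u$ is plurisubharmonic on $\{u>0\}$.

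Put $\varphi=\max\{0,\frac1n\log(u/t)\}$, which is continuous. On $\{u>0\}$, the function $\psi+\varphi$ is a maximum of two plurisubharmonic functions. On the open set $\{u<t\}$ it equals $\psi$. Hence it is plurisubharmonic everywhere, and Theorem B applies. (If $M$ is a point, then $-\log J=\varphi$ and the conclusion is immediate.) ∎

## 5. The main inequality

**Lemma 7.** Let $f$ be a unit vector for which $U=U_f$ is not identically $t$. Let $\mu\in i\mathfrak t$ be dominant, and put
$$Y_j=X_j-(\mu,X_j)I,\qquad b(g)=\sum_j\langle\Pi_gY_jf,f\rangle^2,\qquad d=\operatorname{dist}(\mu,\lambda+\mathbb R\alpha).$$
Then
$$\int_G\Psi''(U)\operatorname{Re}b\,dg\ \ge\ d^2\int_GU^2\Psi''(U)\,dg .\tag{9}$$

The terms of $b$ are squares of complex numbers, so the sign in (9) has to come from the integration.

*Proof.* The set $\{U=t\}$ is null, because $U$ is real analytic.

Fix $m\ge2$. For an operator $Y$ on $V$, let $Y^{(m)}$ be the sum of its $m$ copies acting on the factors of $V^{\otimes m}$. Define the Hermitian operator
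$$D=\frac1{2m}\Big(\sum_j(Y_j^{(m)})^2-m^2d^2\Big)=\frac1{2m}\Big(C-2m\mu^{(m)}+m^2|\mu|^2-m^2d^2\Big),$$
where $C$ is the Casimir operator of $V^{\otimes m}$. We apply Lemma 6 to $\xi_\tau=e^{-\bar\tau D}f^{\otimes m}$. Note that $u_0=U$.

*Step 1: $J$ depends only on $\operatorname{Re}\tau$.* The space $W^{\otimes m}$ is a sum of weight spaces of $V^{\otimes m}$. Thus $C$ commutes with $\Pi^{\otimes m}$, and hence with every $\Pi_x^{\otimes m}$. For real $s$, the operator $e^{isD}$ is the product of a phase, the unitary $e^{isC/2m}$, and the group element $\exp(-is\mu)\in G$. The first two factors leave $u_\tau$ unchanged. The third translates it on $M$, which leaves $J$ unchanged.

By Lemma 6, $\log J$ is therefore concave on $\mathbb R$.

*Step 2: $J$ is bounded below on $[0,\infty)$.* Let $\mathcal V\subset V^{\otimes m}$ be the sum of all irreducible submodules with highest weight in $m\lambda+\mathbb Z\alpha$. As a $K$-module, $W^{\otimes m}$ is generated by weight vectors killed by $e_\alpha$. These vectors are also killed by $\mathfrak u^+$, so they are highest weight vectors for $G$. Hence $W^{\otimes m}\subset\mathcal V$, and every $\Pi_x^{\otimes m}$ vanishes on $\mathcal V^\perp$.

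The operator $D$ preserves every submodule. On a submodule $V_\nu\subset\mathcal V$,
$$2mD\ge|\nu|^2+2(\nu,\delta)-2m(\mu,\nu)+m^2|\mu|^2-m^2d^2\ge|\nu-m\mu|^2-m^2d^2\ge0 .$$
So for $\tau\ge0$ we have $u_\tau\le1$, and therefore $J(\tau)\ge t^{1/n}$.

A concave function on $\mathbb R$ that is bounded below on $[0,\infty)$ is nondecreasing. Thus $J$ is nondecreasing on $\mathbb R$.

*Step 3: differentiation at zero.* Put $a(g)=\sum_j\langle\Pi_gY_j^2f,f\rangle$. Expanding the squares gives
$$\sum_j\big\langle\Pi_g^{\otimes m}(Y_j^{(m)})^2f^{\otimes m},f^{\otimes m}\big\rangle=m(m-1)U^{m-2}b+mU^{m-1}a .$$
Hence, for real $\tau$ and wherever $U>0$,
$$-\partial_\tau\log u_\tau\big|_{\tau=0}=\Big(1-\frac1m\Big)\frac{\operatorname{Re}b}{U^2}+\frac{\operatorname{Re}a}{mU}-d^2 .$$

The integrand of $J$ is a Lipschitz function of the smooth function $u_\tau^m$. It is differentiable at $\tau=0$ off the null set $\{U=t\}$. By dominated convergence,
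$$0\le J'(0)=\frac1n\int_{\{U>t\}}\Big(\frac tU\Big)^{1/n}\Big[\Big(1-\frac1m\Big)\frac{\operatorname{Re}b}{U^2}+\frac{\operatorname{Re}a}{mU}-d^2\Big]dg .$$
The functions $a$ and $b$ are bounded and do not depend on $m$. Let $m\to\infty$ and use (6). ∎

## 6. The maximizers

**Lemma 8.** Let $F:V\to\mathbb R$ be invariant under $G$ and under multiplication by phases. Suppose that its maximum over the unit sphere is attained at $f$, and that
$$F(f+h)=F(f)+2\operatorname{Re}\langle h,y\rangle+A(h)+\operatorname{Re}B(h)+o(\|h\|^2),$$
where $A$ is a Hermitian quadratic form and $B$ is a complex quadratic form. If $X\in i\mathfrak g$ and $Y=X-\langle Xf,f\rangle I$, then $\operatorname{Re}B(Yf)\le0$.

*Proof.* By the Lagrange condition, $y=\ell f$ with $\ell$ real. If $\|f+h\|=1$, then $2\operatorname{Re}\langle h,f\rangle=-\|h\|^2$. So along a smooth curve in the sphere that starts at $f$ with velocity $h$, the second-order Taylor coefficient of $F$ is
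$$A(h)-\ell\|h\|^2+\operatorname{Re}B(h).$$
For the tangent vector $h=Yf$ this is at most zero. For $h=iYf$ it is zero, because $F$ is constant along $e^{isY}f$. Subtract, using $A(ih)=A(h)$ and $B(ih)=-B(h)$. ∎

**Proof of Proposition 4.** Let $P_{p\lambda}$ be the orthogonal projection of $V^{\otimes p}$ onto the submodule $V_{p\lambda}$ generated by $v^{\otimes p}$. Put
$$\Theta(f)=\|P_{2\lambda}(f\otimes f)\|^2=\dim V_{2\lambda}\int_GQ_f^2\,dg,$$
where the second equality is Schur orthogonality. On the unit sphere, $0<\Theta\le1=\Theta(v)$.

Let $\varepsilon\ge0$, and let $f$ be any maximizer of $F=E+\varepsilon\Theta$ on the unit sphere. After translating $f$ by an element of $G$, we may assume that
$$\mu=\sum_j\langle X_jf,f\rangle X_j$$
is a dominant element of $i\mathfrak t$.

Since $U_v$ equals $1$ at the identity, we have $E(f)\ge E(v)>0$. So $\{U_f>t\}$ has positive measure, and $\{U_f=t\}$ is null by analyticity. Now
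$$U_{f+h}=U_f+2\operatorname{Re}\langle\Pi_gh,f\rangle+\|\Pi_gh\|^2,$$
and $\Psi'$ is Lipschitz and smooth away from $t$. By dominated convergence, $F$ has the expansion required in Lemma 8, with
$$B(h)=\int_G\Psi''(U_f)\langle\Pi_gh,f\rangle^2\,dg+2\varepsilon\langle P_{2\lambda}(h\otimes h),f\otimes f\rangle .$$

On $V_{2\lambda}$ the operator $\sum_jX_j\otimes X_j$ equals $|\lambda|^2$, by the formula for the Casimir eigenvalues. With $Y_j$ as in Lemma 7, it follows that on $V_{2\lambda}$
$$\sum_jY_j\otimes Y_j=|\lambda|^2-\mu^{(2)}+|\mu|^2\ge|\lambda-\mu|^2 .$$
Lemmas 7 and 8 now give
$$0\ge\sum_j\operatorname{Re}B(Y_jf)\ge d^2\int_GU_f^2\Psi''(U_f)\,dg+2\varepsilon|\lambda-\mu|^2\Theta(f).\tag{10}$$
The integral in (10) is strictly positive.

*The inequality for pure states.* Take $\varepsilon>0$. Then (10) forces $\mu=\lambda$. So the element $\lambda\in i\mathfrak t$ has expectation $|\lambda|^2$ in $f$, and by (4), $f$ is a multiple of $v$. Thus $v$ maximizes $E+\varepsilon\Theta$ for every $\varepsilon>0$, and hence it maximizes $E$. By Lemma 5, every unit vector $f$ satisfies
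$$H_t(f)\le E(f)\le E(v)=H_t(v).$$

*Equality for pure states.* Suppose $H_t(f)=H_t(v)$. Then $f$ maximizes $E$, and $H_t(f)=E(f)$. Translate $f$ as above and use (10) with $\varepsilon=0$. We get $d=0$, so
$$\langle\zeta f,f\rangle=(\zeta,\mu)=(\zeta,\lambda).$$
Hence $f$ lies in $W$, the top eigenspace of $\zeta$. By Lemma 5, $f$ is coherent.

*Mixed states.* Write $\rho=\sum p_if_if_i^*$ with $p_i>0$ and the $f_i$ orthonormal. By convexity,
$$H_t(\rho)\le\sum p_iH_t(f_i)\le H_t(v).$$
Suppose equality holds. Then every $f_i$ is coherent, and by continuity $(Q_\rho-t)_+=\sum p_i(Q_{f_i}-t)_+$ everywhere. At a point where $gv$ is a multiple of $f_1$, this reads $(p_1-t)_+=p_1(1-t)$. That forces $p_1=1$. ∎

## 7. Stability

**Proposition 9.** For each $t\in(0,1)$ there is $c>0$ such that $H_t(v)-H_t(\rho)\ge c\,\Delta(\rho)$ for every state $\rho$.

*Proof. Step 1: level sets.* Every $t\in(0,1)$ is a regular value of $Q_v$. To see this, let $y$ be coherent with $0<|\langle y,v\rangle|<1$, and let $X=\lambda\in i\mathfrak t$. The vectors $e^{sX}y/\|e^{sX}y\|$ are coherent. At $s=0$, the logarithmic derivative of their squared overlap with $v$ is $2(|\lambda|^2-\langle Xy,y\rangle)$, which is positive by (4).

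For a smooth function $\phi$ on $G$, define
$$I_t(\phi)=\int_{\{Q_v>t\}}\phi\,dg,\qquad S_t(\phi)=-\partial_tI_t(\phi).$$
Both are smooth in $t\in(0,1)$. By the coarea formula, $S_t$ is integration against a smooth positive density on the hypersurface $\{Q_v=t\}$. This hypersurface is nonempty, because $Q_v$ takes the values $0$ and $1$.

For $y\ne0$, the zero set of $Q_y$ is the preimage of the zero set of a nonzero holomorphic section on $G/T$. So it contains no real hypersurface. Hence
$$S_t(1)>0,\qquad S_t(Q_y)>0\quad(y\ne0).\tag{11}$$

For Hermitian $\eta$ near $0$, the derivative of $H_t$ at $vv^*+\eta$ is $\eta'\mapsto\int_{\{Q_v+Q_\eta>t\}}Q_{\eta'}\,dg$. By the implicit function theorem this depends smoothly on $\eta$. Thus
$$H_t(vv^*+\eta)=H_t(v)+I_t(Q_\eta)+\tfrac12S_t(Q_\eta^2)+O(\|\eta\|^3).\tag{12}$$

*Step 2: expansion at the coherent state.* Write a state as
$$\rho=(1-\varepsilon)vv^*+hv^*+vh^*+\sigma,$$
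where $h\perp v$ and $\sigma$ is the compression of $\rho$ to $v^\perp$. Then $\operatorname{tr}\sigma=\varepsilon$, and the Cauchy–Schwarz inequality for $\rho$ gives $\sigma\ge hh^*$. So we can write
$$\sigma=hh^*+\sum_iy_iy_i^*,\qquad y_i\perp v,\qquad\|h\|^2+\sum_i\|y_i\|^2=\varepsilon .$$

The functionals $I_t$ and $S_t$ are invariant under left translation by $T$. If $h$ has weight $\lambda-\omega$, then $Q_{hv^*}$ transforms under these translations by the character $e^\omega$. Here $\omega$ is a nonzero sum of positive roots. Decomposing a general $h\perp v$ into weight vectors, we obtain
$$I_t(Q_{hv^*})=0,\qquad S_t(Q_{hv^*}^2)=0 .$$
Also $|Q_{hv^*}|^2=Q_hQ_v$. Define the $T$-invariant Hermitian quadratic form
$$q_t(y)=I_t(Q_y)-\|y\|^2I_t(Q_v)+tS_t(Q_y).$$
Then (12) becomes
$$H_t(\rho)-H_t(v)=q_t(h)+\sum_i\big[q_t(y_i)-tS_t(Q_{y_i})\big]+O(\varepsilon^{3/2}).\tag{13}$$

For the pure state proportional to $v+sy$ with $y\perp v$, the right side of (13) is $s^2q_t(y)+O(s^3)$. Proposition 4 therefore gives
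$$q_t\le0\ \text{ on }v^\perp,\quad\text{for every }t\in(0,1).\tag{14}$$

*Step 3: nondegeneracy.* Let $\mathcal N$ be the orthogonal complement of $v$ and all the vectors $e_{-\beta}v$, $\beta\in R_+$. We show that $q_t$ is negative definite on $\mathcal N$. By $T$-invariance it suffices to consider a nonzero $h\in\mathcal N$ of a single weight $\lambda-\omega$.

For an integer $p\ge1$, put $h_p=P_{p\lambda}(h\otimes v^{\otimes(p-1)})$. Then $e_\beta h_p=(e_\beta h)_p$ for $\beta\in R_+$, and Schur orthogonality gives
$$\|h_p\|^2=\dim V_{p\lambda}\int_GQ_v^{p-1}Q_h\,dg .$$
On vectors of weight $\nu$, the Casimir operator is $|\nu|^2+2(\nu,\delta)+2\sum_{\beta\in R_+}e_{-\beta}e_\beta$. Applying this to $h_p$ yields
$$2\sum_{\beta\in R_+}\|e_\beta h_p\|^2=\big(a_0+(p-1)a_1\big)\|h_p\|^2,\tag{15}$$
where $a_0=2(\lambda+\delta,\omega)-|\omega|^2$ and $a_1=2(\lambda,\omega)$. By (4), $a_1>0$.

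It follows that
$$2\sum_\beta\int_G\chi(Q_v)Q_{e_\beta h}\,dg=\int_G\big[a_0\chi(Q_v)+a_1Q_v\chi'(Q_v)\big]Q_h\,dg$$
for all polynomials $\chi$, and hence for all $\chi\in C^1[0,1]$. Let $\chi$ approximate the indicator function of $(t,1]$. This gives
$$2\sum_\beta I_t(Q_{e_\beta h})=a_0I_t(Q_h)+a_1tS_t(Q_h).$$
Apply $1-t\partial_t$ to this identity, and subtract $I_t(Q_v)$ times the case $p=1$ of (15). The result is
$$2\sum_\beta q_t(e_\beta h)=a_0q_t(h)-a_1t^2\partial_tS_t(Q_h).$$
The definition of $q_t$ gives $\partial_tq_t(h)=t\,\partial_tS_t(Q_h)+t\|h\|^2S_t(1)$. Hence
$$2\sum_\beta q_t(e_\beta h)=a_0q_t(h)-a_1t\,\partial_tq_t(h)+a_1t^2\|h\|^2S_t(1).\tag{16}$$

Since $h\in\mathcal N$, each $e_\beta h$ is orthogonal to $v$. By (14), the left side of (16) is at most zero. Suppose that $q_{t_0}(h)=0$. By (14), $t_0$ maximizes $t\mapsto q_t(h)$, so $\partial_tq_t(h)$ also vanishes at $t_0$. Then the right side of (16) is positive at $t_0$, by (11). This contradiction proves that $q_t(h)<0$ for all $t\in(0,1)$.

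*Step 4: conclusion.* Translate $\rho$ so that $Q_\rho$ is maximal at the identity. Then $\varepsilon=\Delta(\rho)$. Differentiating $Q_\rho$ along $ze_{-\beta}-\bar ze_\beta\in\mathfrak g$, for all $z\in\mathbb C$, shows that $h\in\mathcal N$.

By (11) and (14), the form $y\mapsto q_t(y)-tS_t(Q_y)$ is negative definite on $v^\perp$. Together with Step 3 and (13), this gives
$$H_t(v)-H_t(\rho)\ge c'\varepsilon-O(\varepsilon^{3/2})$$
for some $c'>0$. This proves the claim when $\Delta(\rho)\le\varepsilon_0$, for some $\varepsilon_0>0$. On the compact set of states with $\Delta(\rho)\ge\varepsilon_0$, the deficit is continuous and, by Proposition 4, positive. So it is bounded below there by a positive constant. ∎

## 8. Proof of Theorem 1 and the corollaries

Let $\nu=\Phi''$, a positive measure on $(0,1)$. There are constants $a,b$ such that
$$\Phi(s)=a+bs+\int_{(0,1/2)}(t-s)_+\,d\nu(t)+\int_{[1/2,1)}(s-t)_+\,d\nu(t).$$
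The functions $(t-s)_+$ and $(s-t)_+$ differ by an affine function of $s$, and all Husimi functions of states have the same mean. Tonelli's theorem and Proposition 4 therefore give
$$\int_G\Phi(Q_v)\,dg=\int_G\Phi(Q_\rho)\,dg+\int_{(0,1)}\big(H_t(v)-H_t(\rho)\big)\,d\nu(t),$$
with a nonnegative last integrand. This proves the inequality in (1).

For integers $p\ge0$, Schur orthogonality and Weyl's dimension formula give
$$\int_GQ_v^p\,dg=\frac1{\dim V_{p\lambda}}=\prod_{\beta\in R_+}\Big(1+p\frac{(\lambda,\beta)}{(\delta,\beta)}\Big)^{-1}.$$
These are the moments of $\prod_\beta r_\beta^{(\lambda,\beta)/(\delta,\beta)}$ for independent uniform variables $r_\beta$. A probability measure on $[0,1]$ is determined by its moments, so the identity in (1) follows.

For (b), let $c(t)$ be the infimum of $(H_t(v)-H_t(\rho))/\Delta(\rho)$ over all non-coherent states. As an infimum of continuous functions of $t$, it is Borel measurable. By Proposition 9 it is positive everywhere. If $\Phi$ is not affine, then $\nu\ne0$, so (2) holds with $c=\int c(t)\,d\nu(t)>0$. ∎

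**Proof of Corollary 2.** The measure of $\{Q_v>t\}$ decreases continuously from $1$ to $0$, so $\Omega^*$ exists. We have
$$\int_\Omega Q_\rho\,dg\le t|\Omega|+H_t(\rho)\le t|\Omega^*|+H_t(v)=\int_{\Omega^*}Q_v\,dg .$$
The second inequality is an equality exactly when $\rho=(gv)(gv)^*$ for some $g$. In that case, the first is an equality exactly when $\Omega=\{Q_\rho>t\}=g\Omega^*$ up to a null set. ∎

**Proof of Corollary 3.** Apply Theorem 1 to $\Phi(s)=-s^p$ and to $\Phi(s)=-\log s$. ∎
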